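\documentclass[12pt]{amsart}

\usepackage{amssymb}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}

\numberwithin{equation}{section}

\newcommand{\R}{\mathbf{R}}
\newcommand{\Z}{\mathbf{Z}}
\newcommand{\lle}{\preccurlyeq}
\newcommand{\Leg}{\mathcal{Q}}

\begin{document}

\title[The Weyl bound at arbitrary level]{The Weyl bound for primitive $L$-functions of arbitrary level and large weight}
\author{Claude}
\date{Autonomous unpublished manuscript}

\keywords{primitive forms, $L$-functions, subconvexity, fourth moment}
\subjclass[2020]{Primary: 11F66; Secondary: 11F72}

\begin{abstract}
We prove the Weyl bound $L(1/2,f)\ll (Nk^2)^{1/6+\epsilon}$ for every primitive cusp form $f$ of weight or spectral parameter $k$, trivial nebentypus and level $N\leq k^{50/71}$. The level may be prime. The bound follows from an estimate for the fourth moment that is uniform in the level, the weight and the length of the interval of weights.
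\end{abstract}

\maketitle

\tableofcontents

\section{Introduction}

The central value of an $L$-function is at most the power $1/4+\epsilon$ of its analytic conductor. The exponent $1/6$, named after Weyl, is the traditional benchmark for improvements of this estimate. For modular $L$-functions it is known when the level is fixed, and when the level has a special multiplicative shape, such as an odd square. Here we reach it simultaneously in the level and in the weight, with no assumption on the factorization of the level.

Let $H^*(N)$ be the set of primitive cusp forms of level $N$ and trivial nebentypus, holomorphic or Maass. For holomorphic $f$ let $k_f$ be the weight. For a Maass form with eigenvalue $1/4+t_f^2$ put $k_f=2+2|t_f|$. In both cases the analytic conductor is of size $Nk_f^2$. Let $0\leq\theta\leq 7/64$ be an admissible exponent towards the Ramanujan and Selberg conjectures for Maass forms. By Kim and Sarnak \cite{KS} one can take $\theta=7/64$.

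\begin{thm}\label{thm:weyl}
Let $f\in H^*(N)$ and $k=k_f$. If $N\leq k^{(1-2\theta)/(1+\theta)}$, in particular if $N\leq k^{50/71}$, then
\begin{equation}\label{eq:weyl}
L(1/2,f)\ll_{\epsilon}(Nk^2)^{1/6+\epsilon}.
\end{equation}
For all $N$ and $k$ one has
\begin{equation}\label{eq:allN}
L(1/2,f)\ll_{\epsilon}(Nk)^{\epsilon}\left(N^{(1+\theta)/6}k^{1/3}+(Nk)^{1/4}\right).
\end{equation}
\end{thm}

Both bounds come from the following estimate for the fourth moment.

\begin{thm}\label{thm:main}
For $N\geq1$, $K\geq2$ and $1\leq\Delta\leq K$
\begin{equation}\label{eq:main}
\sum_{\substack{f\in H^*(N)\\ K\leq k_f\leq K+\Delta}}|L(1/2,f)|^4\ll_{\epsilon}(NK)^{\epsilon}
\left(NK\Delta+\frac{N^{1/2}K^{3/2}}{\Delta^{1/2}}\,\Lambda\right),
\end{equation}
where
\begin{equation}\label{eq:Lambda}
\Lambda=\min\left(N^{\theta},\ 1+N^{1/2}(\Delta/K)^{1/2-\theta}\right).
\end{equation}
\end{thm}

The first term in \eqref{eq:main} is the size predicted by the Lindel\"of hypothesis. For instance, it dominates for a single weight $k$ as soon as $N\geq k^{32/25}$. Let us compare these statements with earlier work.

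First, for $N=1$ the bound \eqref{eq:weyl} is due to Ivi\'c \cite{Iv} for Maass forms and to Peng \cite{Pe} for holomorphic forms. For Maass forms of level one, theorem \ref{thm:main} is the theorem of Jutila \cite{J} on intervals of length $K^{1/3}$. It was extended to shifted values by Jutila and Motohashi \cite{JM}. For Rankin--Selberg and triple product $L$-functions see \cite{JM, LLY, BJN, W}.

Second, Weyl bounds with growing level were obtained from the cubic moment by Conrey and Iwaniec \cite{CI}, Young \cite{Y}, Petrow and Young \cite{PY}, and Wu and Xi \cite{WX}. This method has led to the following result.

\begin{thm}\label{thm:HPY}(corollary 1.2 of Hu, Petrow and Young \cite{HPY})
Let $N=\prod p^{\alpha_p}$ be square-full, with $\alpha_2=0$ or $\alpha_2\geq1000$. For $f\in H^*(N)$ and $k=k_f$
\begin{equation*}
L(1/2,f)\ll_{\epsilon}(Nk)^{\epsilon}k^{1/3}\prod_{p}p^{\lceil\alpha_p/2\rceil/3}.
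\end{equation*}
\end{thm}

This exceeds \eqref{eq:weyl} by $p^{1/6}$ for every odd $\alpha_p$. The exponent $\alpha_p=3$ was treated by Yang \cite{Ya2}; see also Miao and Zhang \cite{MZ}. These arguments use thin families cut out by the local components at the primes dividing $N$, and no such families are available when $p\,\|\,N$. For prime $N$ the best that a cubic moment over all forms of a given weight can yield is $(Nk)^{1/3+\epsilon}$. At $N\asymp k^{1/2}$, for example, convexity gives $k^{5/8+\epsilon}$, the cubic moment would give $k^{1/2+\epsilon}$, and theorem \ref{thm:weyl} gives $k^{5/12+\epsilon}$.

Third, subconvexity in all parameters at once was proved by Michel and Venkatesh \cite{MV}; for recent progress see Yang \cite{Ya1}. For prime level and fixed weight K\i ral and Young \cite{KY} and Blomer and Khan \cite{BK} obtained exponents slightly above $1/5$. To our knowledge, \eqref{eq:weyl} is the first bound of Weyl strength for forms of prime level in which the level is a positive power of the conductor. Theorem \ref{thm:weyl} gives nothing beyond convexity when $k$ is fixed.

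We pass from the trace formula to the additive divisor problem, and then to the spectral large sieve, as Jutila did in \cite{J}. The outcome is essentially a fourth moment of level one twisted by the Hecke eigenvalue at $N$. This exchange of level and twist is the reciprocity of Blomer and Khan \cite{BK}, which extends that of Kuznetsov and Motohashi \cite{M3}; a variant for a thin family appears in Khan \cite{Kh2}. Estimating the eigenvalue pointwise costs $N^{\theta}$ and leads to \eqref{eq:allN}. To reach the exponent $1/6$ we show that Hecke eigenvalues are of Ramanujan size on average against the fourth power of the central value. Let $u_j$ be the Maass forms in $H^*(1)$, with spectral parameters $t_j>0$, Hecke eigenvalues $\lambda_j(n)$ and the harmonic weights $\omega_j$ of section \ref{section3}.

\begin{thm}\label{thm:twisted}
For $Y\geq1$ and every integer $d\geq 1$
\begin{equation}\label{eq:twisted}
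\mathcal{M}(Y,d):=\sum_{t_j\leq Y}\omega_j\lambda_j(d)^2L(1/2,u_j)^4\ll_{\epsilon}(dY)^{\epsilon}\left(Y^2+d\,Y^{1+2\theta}\right).
\end{equation}
\end{thm}

Its proof uses the trace formula with opposite signs, as in \cite{M2}, and Voronoi summation in both variables, as in \cite{M3}. The closest earlier result is Khan's bound for the fifth moment in the weight aspect \cite{Kh1}.

The first entry of the minimum \eqref{eq:Lambda} involves only the Ramanujan conjecture, and the second only the Selberg conjecture. Either conjecture would therefore extend \eqref{eq:weyl} to all $N\leq k$.

Sections \ref{section2} and \ref{section3} collect the tools. In sections \ref{section4} and \ref{section5} we study the integral transforms attached to the short interval of weights. Theorem \ref{thm:twisted} is proved in section \ref{section6}, and the off-diagonal term of level $N$ is estimated in section \ref{section7}. Theorems \ref{thm:weyl} and \ref{thm:main} are deduced in section \ref{section8}.

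\section{Notation and standard tools}\label{section2}

Fix a small $\eta>0$. Put $Q=NK$, except in section \ref{section6}, where $Q=Y$. Let
\begin{equation*}
P=Q^{\eta}.
\end{equation*}
We may assume that $Q$ is large in terms of $\eta$. We write $a\lle b$ if $a\ll_{\eta}P^{c}b$ for an absolute constant $c$. A quantity is negligible if it is $O_{\eta,A}(Q^{-A})$ for every $A$. In bounds for derivatives the implied constant may depend on the order, but $c$ does not.

Fix a smooth $\psi\geq0$ supported in $[1,2]$ such that $\sum_X\psi(y/X)=1$ for $y>0$, where $X$ runs over the integral powers of $\sqrt2$. All dyadic partitions are made with $\psi$.

\begin{lem}\label{lem:osc}
Let $\Omega$ be smooth and supported in an interval $I$, with $\Omega^{(j)}\ll Z^j$ for $j\geq0$. Let $\Psi$ be real and smooth on $I$.
\begin{enumerate}
\item If $|\Psi'|\gg D$ and $\Psi^{(j)}\ll DZ^{j-1}$ for $j\geq2$, then $\int\Omega e^{i\Psi}\ll_A|I|(Z/D)^A$.
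\item If $|\Psi''|\gg D$, then $\int\Omega e^{i\Psi}\ll(1+Z|I|)D^{-1/2}$.
\end{enumerate}
\end{lem}

These are repeated integration by parts and van der Corput's second derivative test.

Let $\tau(n)$ be the divisor function and $\tau_{it}(n)=\sum_{ab=n}(a/b)^{it}$. Let $S(m,n;c)$ be the Kloosterman sum. Apart from Weil's bound we use
\begin{equation}\label{eq:gcd}
|S(0,n;c)|\leq(n,c),\qquad \sum_{1\leq n\leq y}(n,c)\leq y\,\tau(c).
\end{equation}

\begin{lem}\label{lem:voronoi}(Voronoi's formula, section 4.5 of \cite{IK})
Let $(a,c)=1$ and let $\Omega$ be smooth and compactly supported in $(0,\infty)$. With $\mathcal{J}^+=-2\pi Y_0$ and $\mathcal{J}^-=4K_0$ one has
\begin{multline*}
\sum_{m\geq1}\tau(m)e\left(\frac{am}{c}\right)\Omega(m)=\frac1c\int_0^{\infty}(\log y+2\gamma-2\log c)\Omega(y)dy\\
+\frac1c\sum_{\pm}\sum_{m\geq1}\tau(m)e\left(\mp\frac{\overline{a}m}{c}\right)\int_0^{\infty}\mathcal{J}^{\pm}\left(\frac{4\pi\sqrt{my}}{c}\right)\Omega(y)dy.
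\end{multline*}
\end{lem}

For $z>0$ and $j\geq0$ the kernels satisfy
\begin{gather}
Y_0(z)=\sum_{\pm}e^{\pm iz}\mathcal{Y}_{\pm}(z),\qquad z^j\mathcal{Y}_{\pm}^{(j)}(z)\ll z^{-1/2},\label{eq:Y0}\\
z^jK_0^{(j)}(z)\ll(1+|\log z|)e^{-z/2},\qquad Y_0(z)\ll 1+|\log z|.\label{eq:K0}
\end{gather}

\begin{thm}\label{thm:DI}(theorem 9 of \cite{DI})
Let $(r,s)=1$ and $M_1,M_2,C_1\geq1/2$. Let $\Omega(m,n,c)$ be smooth and supported in $[M_1,2M_1]\times[M_2,2M_2]\times[C_1,2C_1]$, with $\partial_m^{i}\partial_n^{i'}\partial_c^{j}\Omega\ll M_1^{-i}M_2^{-i'}C_1^{-j}$ for $0\leq i,i',j\leq2$. Put $C_0=s\sqrt{r}\,C_1$. Then for any complex $a_m$, $b_n$
\begin{multline*}
\sum_{(c,r)=1}\sum_{m,n}a_mb_n\Omega(m,n,c)S(m\overline{r},\pm n;sc)\ll_{\epsilon}(rsC_1M_1M_2)^{\epsilon}\|a\|_2\|b\|_2\\
\times\left(1+\frac{C_0}{\sqrt{M_1M_2}}\right)^{2\theta}\left(C_0+\sqrt{M_1M_2}\right)\left(1+\frac{M_1}{rs}\right)^{1/2}\left(1+\frac{M_2}{rs}\right)^{1/2}.
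\end{multline*}
\end{thm}

Finally, we use the convexity bound and the fourth moment bound for $\zeta(s)$, and the estimate $1/\zeta(1+it)\ll\log(2+|t|)$.

\section{Primitive forms and the trace formulas}\label{section3}

Let $f\in H^*(N)$ have first Fourier coefficient one and normalized Hecke eigenvalues $\lambda_f(n)$. The Hecke relations
\begin{equation}\label{eq:hecke}
\lambda_f(m)\lambda_f(n)=\sum_{\substack{d|(m,n)\\(d,N)=1}}\lambda_f\left(\frac{mn}{d^2}\right)
\end{equation}
give
\begin{equation}\label{eq:square}
L(s,f)^2=\zeta^{(N)}(2s)\sum_{n\geq1}\frac{\tau(n)\lambda_f(n)}{n^s},
\end{equation}
where $\zeta^{(N)}$ is the zeta function without the Euler factors at $p|N$.

With the Petersson norm taken over $\Gamma_0(N)\backslash\mathbb{H}$, put
\begin{equation*}
\omega_f=\frac{\Gamma(k_f)}{(4\pi)^{k_f-1}\|f\|^2}\qquad\text{or}\qquad\omega_f=\frac{1}{\cosh(\pi t_f)\|f\|^2},
\end{equation*}
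according as $f$ is holomorphic or a Maass form. The upper bound for the adjoint $L$-function at $1$ (see \cite{Iw} for Maass forms) gives
\begin{equation}\label{eq:omega}
\omega_f\gg_{\epsilon}N^{-1}(Nk_f)^{-\epsilon}.
\end{equation}

\begin{thm}\label{thm:sieve}(theorem 2 of \cite{DI})
For $Y,M\geq1$ and any complex $a_n$
\begin{equation*}
\sum_{\substack{f\in H^*(N)\\k_f\leq Y}}\omega_f\Bigl|\sum_{n\leq M}a_n\lambda_f(n)\Bigr|^2\ll_{\epsilon}M^{\epsilon}\left(Y^2+\frac MN\right)\|a\|_2^2.
\end{equation*}
The same bound holds for the Fourier coefficients of a full orthogonal basis of cusp forms of level $N$.
\end{thm}

A standard consequence is $\mathcal{M}(Y,1)\ll Y^{2+\epsilon}$; see chapter 3 of \cite{M2}. Hence
\begin{equation}\label{eq:pointwise}
\mathcal{M}(Y,d)\ll_{\epsilon}d^{2\theta+\epsilon}Y^{2+\epsilon}.
\end{equation}

\begin{lem}\label{lem:afe}
Let $f\in H^*(N)$ and $K\leq k_f\leq2K$. Put $w_t(y)=\psi(y)y^{-1/2-\eta-it}$. Then
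\begin{equation*}
|L(1/2,f)|^4\lle1+\sum_X\frac1X\int_{-P}^{P}\Bigl|\sum_n\tau(n)\lambda_f(n)w_t(n/X)\Bigr|^2dt,
\end{equation*}
where $X$ runs over the powers of $\sqrt2$ in $[1/2,PNK^2]$.
\end{lem}
\begin{proof}
Let $L_{\infty}$ be the Gamma factor of $f$. The square of the completed $L$-function is invariant under $s\mapsto1-s$. By \eqref{eq:square}, for any $\sigma>0$
\begin{equation*}
L(1/2,f)^2=\sum_n\frac{\tau(n)\lambda_f(n)}{\pi i\sqrt n}\int\limits_{\Re s=\sigma}\zeta^{(N)}(1+2s)\frac{L_{\infty}(1/2+s)^2}{L_{\infty}(1/2)^2}\left(\frac Nn\right)^se^{s^2}\frac{ds}{s}.
\end{equation*}
The quotient of Gamma factors is $\ll_{\sigma}K^{2\sigma}e^{O(|s|)}$. Make a dyadic partition in $n$. The pieces with $X>PNK^2$ are negligible, as we see by taking $\sigma$ large. In the other pieces take $\sigma=\eta$, truncate at $|\Im s|=P$ and apply Cauchy's inequality.
\end{proof}

In the rest of this section and in sections \ref{section4}, \ref{section5} and \ref{section7} we assume that
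\begin{equation}\label{eq:range}
K\geq P^{100},\qquad P^{10}\leq\Delta\leq K^{1/2}.
\end{equation}
Let $\mathcal{H}$ be either the set of holomorphic forms or the set of Maass forms in $H^*(N)$ with $K\leq k_f\leq K+\Delta$. To each case we attach a kernel $B$ and a function $\kappa$.

In the holomorphic case fix a smooth $h_0\geq0$ supported in $[-2,2]$, with $h_0\geq1$ on $[-1,1]$, and put
\begin{equation}\label{eq:Bhol}
B(x)=\sum_{k\text{ even}}i^kh_0\left(\frac{k-1-K}{\Delta}\right)J_{k-1}(x),\qquad\kappa(v)=\cos v.
\end{equation}
In the Maass case put $h_1(t)=e^{-(2t-K)^2/\Delta^2}+e^{-(2t+K)^2/\Delta^2}$ and
\begin{equation}\label{eq:Bmaass}
B(x)=\frac{2i}{\pi K}\int_{\R}J_{2it}(x)\frac{t\,h_1(t)}{\cosh\pi t}dt,\qquad\kappa(v)=\cosh v.
\end{equation}

\begin{lem}\label{lem:trace}
For any complex $a_n$ supported on $n\leq Q^3$
\begin{multline*}
\frac{1}{NK}\sum_{f\in\mathcal{H}}\Bigl|\sum_na_n\lambda_f(n)\Bigr|^2\\
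\lle\Delta\|a\|_2^2+\Biggl|\sum_{m,n}a_m\overline{a_n}\sum_{N|c}\frac{S(m,n;c)}{c}B\left(\frac{4\pi\sqrt{mn}}{c}\right)\Biggr|.
\end{multline*}
\end{lem}
\begin{proof}
Insert the weights $\omega_f$ by \eqref{eq:omega}, together with $h_0((k_f-1-K)/\Delta)$ or $h_1(t_f)$. By positivity extend the sum to the whole spectrum of $\Gamma_0(N)$ of the given type. Then apply the formula of Petersson or of Kuznetsov (proposition 14.5 and theorem 16.3 of \cite{IK}). At exceptional eigenvalues $h_1$ need not be positive. However, it is $O(e^{-K})$ there by \eqref{eq:range}, so these terms are negligible by theorem \ref{thm:sieve}.
\end{proof}

\section{Transforms of the Bessel kernel}\label{section4}

\begin{lem}\label{lem:B}
There are smooth functions $\phi_{\pm}$ supported in $[-P,P]$, with all Schwartz seminorms bounded, such that for $x>0$
\begin{equation}\label{eq:Bint}
B(x)=\Delta\sum_{\pm}\int_{\R}\phi_{\pm}(\Delta v)e^{iKv\pm ix\kappa(v)}dv+O(Q^{-A}).
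\end{equation}
For $x\leq K$ one has $B(x)\ll Q^{-A}x^{2/3}$.
\end{lem}
\begin{proof}
In the holomorphic case express $h_0$ through its Fourier transform and use (10.12.3 of \cite{HMF})
\begin{equation*}
\sum_{l\text{ odd}}(-1)^{(l-1)/2}J_l(x)e^{-ilv}=\sin(x\cos v).
\end{equation*}
In the Maass case formula 10.9.8 of \cite{HMF} gives
\begin{equation*}
B(x)=\frac{2}{\pi^2K}\int_{\R}\cos(x\cosh v)\int_{\R}t\tanh(\pi t)h_1(t)e^{2itv}dt\,dv.
\end{equation*}
The two Gaussians in $h_1$ contribute equally. In the first one we replace $\tanh\pi t$ by $1$. This changes the inner integral by $O(Q^{-A}(1+v^2)^{-1})$, and what remains is
\begin{equation*}
\frac{\Delta}{4}e^{iKv}\int_{\R}(K+\Delta y)e^{-y^2+i\Delta vy}dy.
\end{equation*}
In both cases a smooth truncation at $|\Delta v|\leq P$ yields \eqref{eq:Bint}.

If $x\leq K$, the integral in \eqref{eq:Bint} is negligible by lemma \ref{lem:osc} with $D=K$ and $Z=\Delta$. If $x\leq1$, we also have $B(x)\ll K^2x^{3/4}$. This is clear for \eqref{eq:Bhol}, and for \eqref{eq:Bmaass} it follows by moving the contour to $\Im t=-3/8$. The two bounds imply the last assertion.
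\end{proof}

Now let $K/2\leq R\ll PK^2$ and put
\begin{equation}\label{eq:T}
T=K^2/R.
\end{equation}

\begin{lem}\label{lem:BR}
One has $\psi(x/R)B(x)=B_R(x)+O(Q^{-A})$, where
\begin{equation}\label{eq:BR}
B_R(x)=\Delta\,\psi(x/R)\sum_{\pm}\int_{\R}\chi_{\pm}(v)e^{iKv\pm ix\kappa(v)}dv
\end{equation}
and each $\chi=\chi_{\pm}$ is smooth, bounded and has the following properties.
\begin{enumerate}
\item If $T\leq P^{10}$, then $\chi$ is supported in $|v|\leq P^{11}/K$.
\item If $T>P^{10}$, then $\chi$ is supported in $T/(8K)\leq|v|\leq8T/K$ and $\chi^{(j)}\ll(K/T)^j$. It vanishes unless $T\leq8PK/\Delta$.
\end{enumerate}
\end{lem}
\begin{proof}
In \eqref{eq:Bint} we have $|v|\leq P^{-9}$, so that $|\kappa'(v)|=(1+o(1))|v|$. Also $v^j\partial_v^j\phi_{\pm}(\Delta v)\ll1$. Let $x\in[R,2R]$.

On a dyadic piece $|v|\asymp v_0$ contained in $|v|\geq4T/K$ we apply lemma \ref{lem:osc} with $D=Rv_0$ and $Z=1/v_0$. The piece is negligible if $Rv_0^2\gg P$. This holds for $v_0\gg P^{11}/K$ in the first case, and for all such pieces in the second case.

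In the second case the range $|v|\leq T/(4K)$ is negligible too, by the same lemma with $D=K$ and $Z=\max(\Delta,K/T)$. We take for $\chi_{\pm}(v)$ the product of $\phi_{\pm}(\Delta v)$ and the remaining cutoff.
\end{proof}

Call a function $G$ admissible if
\begin{equation}\label{eq:G}
G(z)=\frac{\Delta}{\sqrt R}\int_{\R}\chi(v)e^{iKv}\Phi\bigl(R(z-\kappa(v)),z\bigr)dv,
\end{equation}
where $\chi$ is as in lemma \ref{lem:BR}, and $\Phi(\xi,z)$ is smooth, vanishes for $|\xi|\geq P^3$ and satisfies $\partial_z^j\Phi\ll1$ for $1/2\leq z\leq2$ and $j\geq0$.

\begin{lem}\label{lem:hankel}
Let $1/2\leq X\leq PNK^2$ and let $w$ be smooth and supported in $[1,2]$, with $w^{(j)}\ll P^j$. For $n\in[X,2X]$ and $c\asymp X/R$ put $\Omega(y)=w(y/X)B_R(4\pi\sqrt{ny}/c)$. Then the integrals of $\Omega(y)$ against $1$ and $\log y$ are negligible, its integral against $K_0(4\pi\sqrt{my}/c)$ is $O(Q^{-A}m^{-2})$, and
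\begin{multline*}
\int_0^{\infty}Y_0\left(\frac{4\pi\sqrt{my}}{c}\right)\Omega(y)dy\\
=X\sum_{\pm}\int_{-P^2}^{P^2}\left(\frac{c^2}{n}\right)^{it}G_{t,\pm}\left(\sqrt{\frac mn}\right)dt+O(Q^{-A}m^{-2}),
\end{multline*}
where the $G_{t,\pm}$ are admissible and do not depend on $m$, $n$ or $c$.
\end{lem}
\begin{proof}
The phases $\pm4\pi\sqrt{ny}\,\kappa(v)/c$ have $y$-derivative of size $R/X$. So the first two assertions follow from \eqref{eq:K0} and lemma \ref{lem:osc} with $Z=P/X$.

For the last one write $yw(y)=\int_{\R}\widehat w(t)y^{it}dt$, where $\widehat w(t)\ll(1+|t|/P)^{-A}$. The substitution $x=4\pi\sqrt{ny}/c$ turns the integral into
\begin{equation*}
2X\int_{\R}\widehat w(t)\left(\frac{c^2R^2}{16\pi^2nX}\right)^{it}\int_0^{\infty}\left(\frac xR\right)^{2it}B_R(x)Y_0(xz)\frac{dx}{x}\,dt,\qquad z=\sqrt{\frac mn}.
\end{equation*}
Insert \eqref{eq:Y0} and \eqref{eq:BR}. Each of the four resulting integrals over $x$ equals $R^{-1/2}\Phi_0(\xi,z)$, where $\xi=R(z-\kappa(v))$ or $\xi=R(z+\kappa(v))$ and
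\begin{equation*}
\Phi_0(\xi,z)=\sqrt R\int_1^2\psi(y)y^{2it-1}\mathcal{Y}_{\pm}(Ryz)e^{\pm i\xi y}dy.
\end{equation*}
Integration by parts gives
\begin{equation*}
z^j\partial_z^j\Phi_0(\xi,z)\ll z^{-1/2}\left(1+\frac{|\xi|}{1+|t|}\right)^{-A}.
\end{equation*}
Hence we may truncate at $|t|\leq P^2$, and then smoothly at $|\xi|\leq P^3$, with an error $O(Q^{-A}m^{-2})$. This removes the terms with $\xi=R(z+\kappa(v))$. The bounded factors depending only on $t$, $R$ and $X$ are absorbed in $\Phi$.
\end{proof}

\section{Legendre functions and the additive divisor problem}\label{section5}

For $u=\sinh^2(r/2)$ with $r>0$, the Legendre function of the second kind has the classical expansions
\begin{multline}\label{eq:legendre}
\Leg_{\xi-1/2}(1+2u)=\frac{\Gamma(\xi+1/2)^2}{2\Gamma(2\xi+1)u^{\xi+1/2}}\,{}_2F_1\left(\xi+\tfrac12,\xi+\tfrac12;2\xi+1;-\tfrac1u\right)\\
=\sqrt{\pi}\,\frac{\Gamma(\xi+1/2)}{\Gamma(\xi+1)}e^{-(\xi+1/2)r}\,{}_2F_1\left(\tfrac12,\xi+\tfrac12;\xi+1;e^{-2r}\right).
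\end{multline}
For $W$ smooth and compactly supported in $(0,\infty)$ define
\begin{gather*}
D(h;W)=\sum_{n\geq1}\tau(n)\tau(n+h)W(n/h),\\
\Xi(\xi)=\int_0^{\infty}W(u)\Leg_{\xi-1/2}(1+2u)du,\qquad
\Theta(t)=\sum_{\pm}\left(1\pm\frac{i}{\sinh\pi t}\right)\Xi(\pm it).
\end{gather*}

\begin{thm}\label{thm:moto}(theorem 3 of Motohashi \cite{M1})
There are absolute constants $c_1,c_2,c_3$ such that for every integer $h\geq1$
\begin{align*}
D(h;W)={}&\int_0^{\infty}W(u)m_h(u)du+c_1\sqrt h\sum_j\omega_j\lambda_j(h)L(1/2,u_j)^2\Theta(t_j)\\
&+c_2\sqrt h\int_{\R}\tau_{it}(h)\frac{|\zeta(1/2+it)|^4}{|\zeta(1+2it)|^2}\Theta(t)dt\\
&+c_3\sqrt h\sum_g\omega_g\lambda_g(h)L(1/2,g)^2\,\Xi\left(\frac{k_g-1}{2}\right).
\end{align*}
Here $g$ runs over the holomorphic forms in $H^*(1)$, and $m_h(u)$ is a quadratic polynomial in $\log u$ and $\log(1+u)$ with coefficients $O(h^{1+\epsilon})$.
\end{thm}

Suppose for the rest of this section that $P^{10}<T\leq8PK/\Delta$, and put
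\begin{equation}\label{eq:U}
U=\frac{T^2}{K^2}=\frac TR\ll P^{-18}.
\end{equation}
Let $G$ be admissible. In \eqref{eq:G} we have $|\kappa(v)-1|\asymp U$ and $|z-\kappa(v)|\leq P^3/R\leq P^{-7}U$. Hence $G$ is supported in $|z-1|\asymp U$, with $z<1$ in the holomorphic case and $z>1$ in the Maass case. On the relevant side of $1$ we use the coordinates
\begin{equation}\label{eq:coord}
r=r(z)=\log\frac{1+z}{|1-z|},\qquad u=\sinh^2\frac r2=\frac{\min(1,z^2)}{|1-z^2|}.
\end{equation}
For real $s$ with $|s|\leq P^3$ define
\begin{equation}\label{eq:W}
W(u)=|1-z^2|^{-is}G(z).
\end{equation}
This function is supported in $u\asymp e^r\asymp1/U$.

\begin{lem}\label{lem:fourier}
Let $p(r)$ be smooth, with $p^{(j)}\ll1$ for $e^r\asymp 1/U$ and $j\geq0$. For real $t$ put
\begin{equation*}
I(t)=\int_0^{\infty}W(\sinh^2(r/2))p(r)e^{itr}dr.
\end{equation*}
If $T/100\leq|t|\leq100T$, then $I(t)\lle\Delta/K^2$. Otherwise $I(t)\ll Q^{-A}(1+|t|)^{-A}$.
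\end{lem}
\begin{proof}
Insert \eqref{eq:G} and pass from $r$ to $z$, noting that $|r'(z)|=2/|1-z^2|\asymp1/U$. For fixed $v$ substitute $z=\kappa(v)+\xi/R$. This gives
\begin{equation*}
I(t)=\frac{\Delta}{R^{3/2}U}\int_{|\xi|\leq P^3}\int_{\R}\Omega_{\xi}(v)e^{iKv+it\rho(v)}dv\,d\xi,\qquad\rho(v)=r\left(\kappa(v)+\frac{\xi}{R}\right),
\end{equation*}
where $\Omega_{\xi}$ is supported in $T/(8K)\leq|v|\leq8T/K$.

For fixed $\xi$, the function $|1-z|$ of $v$ and its first two derivatives are asymptotic to $v^2/2$, $v$ and $1$. Its higher derivatives are bounded. Therefore $\Omega_{\xi}^{(j)}\ll(P^3K/T)^j$ and
\begin{equation*}
\rho'(v)=-\frac{2+o(1)}{v},\qquad\rho''(v)=\frac{2+o(1)}{v^2},\qquad\rho^{(j)}(v)\ll|v|^{-j}\quad(j\geq1).
\end{equation*}
If $|t|$ is outside $[T/100,100T]$, apply the first part of lemma \ref{lem:osc} with $D=(T+|t|)K/T$ and $Z=P^3K/T$. Otherwise the second derivative of the phase is $\asymp K^2/T=R$ in absolute value. Then the integral over $v$ is $\lle R^{-1/2}$, and $I(t)\lle\Delta/(R^2U)=\Delta/K^2$.
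\end{proof}

\begin{cor}\label{cor:theta}
Let $W$ be given by \eqref{eq:W} and let $h\leq Q^3$. In theorem \ref{thm:moto} the first term, the last term, and the parts of the other two terms with spectral parameter outside $T/100\leq|t|\leq100T$ are negligible. Inside this range
\begin{equation}\label{eq:Theta}
\Theta(t)\lle\frac{\Delta}{K^2\sqrt{TU}}.
\end{equation}
\end{cor}
\begin{proof}
We have $du=\frac12\sinh r\,dr$. For $\Re\xi\geq-1/4$ the coefficients of the last series in \eqref{eq:legendre} are at most $1$ in absolute value. So this series and its derivatives in $r$ are bounded uniformly in $\xi$ on the support of $W$. Thus for real $t$
\begin{equation*}
\Xi(it)=\frac{\Gamma(1/2+it)}{\Gamma(1+it)}U^{-1/2}I(-t),
\end{equation*}
where $I$ is formed with a function $p$ as in lemma \ref{lem:fourier}. This proves \eqref{eq:Theta} and disposes of all other $t$ with $|t|\geq1$.

For bounded $\xi$ with $\Re\xi\geq-1/4$ we absorb $(Ue^r)^{-\xi}$ in $p$. Lemma \ref{lem:fourier} with $t=0$ then shows that $\Xi(\xi)$ is negligible. By Cauchy's formula so is $\Theta(t)$ for $|t|\leq1$, its singularity at $0$ being removable. The same argument treats the first term, and the holomorphic forms of weight at most any fixed $k_0$. For $k_g>k_0$ we have trivially $\Xi((k_g-1)/2)\ll Q^{O(1)}P^{-k_g}$ by \eqref{eq:U}. This suffices if $k_0$ is large in terms of $A$ and $\eta$.
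\end{proof}

\section{The fourth moment: level one}\label{section6}

In this section $Y$ is large, $Q=Y$, $P=Y^{\eta}$ and
\begin{equation*}
F_0(t)=e^{-P^2(t-Y)^2/Y^2}+e^{-P^2(t+Y)^2/Y^2}.
\end{equation*}

\begin{thm}\label{thm:level1}
For $1\leq l\leq Y^2$
\begin{equation}\label{eq:level1}
\sum_j\omega_jF_0(t_j)\lambda_j(l)L(1/2,u_j)^4\lle Y^2+l^{1/2}Y^{1+2\theta}.
\end{equation}
\end{thm}

\begin{proof}[Deduction of theorem \ref{thm:twisted}]
It is enough to treat the range $Y\leq t_j\leq2Y$. If $d\geq Y$, or if $Y$ is bounded, then $d^{2\theta}Y^2\ll dY^{1+2\theta}$ and we use \eqref{eq:pointwise}. Otherwise we majorize the range by $O(P)$ functions of the type $F_0$, with centres in $[Y,2Y]$. Then we write $\lambda_j(d)^2=\sum_{e|d}\lambda_j(e^2)$ and apply \eqref{eq:level1}.
\end{proof}

\subsection{Reduction to Kloosterman sums}

Let $\varepsilon_j=\pm1$ be the parity of $u_j$. Then $L(1/2,u_j)=0$ if $\varepsilon_j=-1$.

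\begin{thm}\label{thm:kuz}(theorem 2.4 of \cite{M2})
Let $F$ be even, holomorphic and rapidly decreasing in $|\Im t|\leq1$. For $m,n\geq1$
\begin{multline*}
\sum_j\varepsilon_j\omega_j\lambda_j(m)\lambda_j(n)F(t_j)+\frac1{\pi}\int_{\R}\frac{\tau_{it}(m)\tau_{it}(n)}{|\zeta(1+2it)|^2}F(t)dt\\
=\sum_{c\geq1}\frac{S(m,-n;c)}{c}F^-\left(\frac{4\pi\sqrt{mn}}{c}\right),
\end{multline*}
where $F^-(x)=4\pi^{-2}\int_{\R}t\sinh(\pi t)K_{2it}(x)F(t)dt$.
\end{thm}

Put $\gamma(s,t)=\pi^{-2s}\Gamma((s+it)/2)^2\Gamma((s-it)/2)^2$ and
\begin{equation*}
V(y,t)=\frac{1}{\pi i}\int\limits_{\Re s=1}\zeta(1+2s)\frac{\gamma(1/2+s,t)}{\gamma(1/2,t)}y^{-s}e^{s^2}\frac{ds}{s}.
\end{equation*}
As a function of $t$ it is even, holomorphic and of polynomial growth in $|\Im t|\leq1$. For real $t$ and any $\sigma>0$, Stirling's formula gives
\begin{equation}\label{eq:V}
y^i(1+|t|)^j\partial_y^i\partial_t^jV(y,t)\ll_{\sigma,i,j}\left(\frac{(1+|t|)^2}{y}\right)^{\sigma}.
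\end{equation}
Define
\begin{equation*}
\mathcal{L}_j=\sum_n\frac{\tau(n)\lambda_j(n)}{\sqrt n}V(n,t_j),\qquad
\mathcal{L}(t)=\sum_n\frac{\tau(n)\tau_{it}(n)}{\sqrt n}V(n,t).
\end{equation*}

\begin{lem}\label{lem:parity}
Up to an error $\lle Y^2$, the left side of \eqref{eq:level1} equals
\begin{equation}\label{eq:full}
\sum_j\varepsilon_j\omega_jF_0(t_j)\lambda_j(l)\mathcal{L}_j^2+\frac1{\pi}\int_{\R}\frac{\tau_{it}(l)\mathcal{L}(t)^2}{|\zeta(1+2it)|^2}F_0(t)dt.
\end{equation}
\end{lem}
\begin{proof}
Only spectral parameters with $Y/2\leq|t|\leq2Y$ matter. By \eqref{eq:square}
\begin{equation*}
\mathcal{L}_j=\frac{1}{\pi i}\int\limits_{\Re s=1/4}L(1/2+s,u_j)^2\frac{\gamma(1/2+s,t_j)}{\gamma(1/2,t_j)}e^{s^2}\frac{ds}{s}.
\end{equation*}
Move the contour to $\Re s=-1/4$ and use the functional equation. For even $u_j$ this gives $\mathcal{L}_j=L(1/2,u_j)^2$.

For odd $u_j$ there is no residue, and the functional equation reads
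\begin{equation*}
\gamma(1-w,t_j)L(1-w,u_j)^2=\left(\frac{\cosh\pi t_j-\cos\pi w}{\cosh\pi t_j+\cos\pi w}\right)^2\gamma(w,t_j)L(w,u_j)^2.
\end{equation*}
The first factor on the right is $1+O(e^{-t_j})$ for $|\Im w|\leq t_j/2$, and the rest of the contour is negligible. So $\mathcal{L}_j=-\mathcal{L}_j+O(Y^{-A})$. Thus the sum in \eqref{eq:full} differs negligibly from the left side of \eqref{eq:level1}.

In the corresponding integral for $\mathcal{L}(t)$ move the contour to $\Re s=\eta$. The residues at $s=1/2\pm it$ are negligible. The convexity bound gives $\mathcal{L}(t)\lle Y$, and the fourth moment of $\zeta$ gives $\int_{Y/2}^{2Y}|\mathcal{L}(t)|dt\lle Y$. Hence the integral in \eqref{eq:full} is $\lle Y^2$.
\end{proof}

Let $\lambda$ be $\lambda_j$ or $\tau_{it}$. The relations \eqref{eq:hecke}, together with the identity $\tau(em)=\sum_{e'|(e,m)}\mu(e')\tau(e/e')\tau(m/e')$, give for any rapidly decreasing $\Omega$
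\begin{equation*}
\lambda(l)\sum_m\tau(m)\lambda(m)\Omega(m)=\sum_{e'|e|l}\mu(e')\tau\left(\frac{e}{e'}\right)\sum_m\tau(m)\lambda\left(\frac{le'}{e}m\right)\Omega(ee'm).
\end{equation*}
Apply this to one of the two factors $\mathcal{L}$ in \eqref{eq:full}. Since $le'/e$ divides $l$, we may rename it $l$, and we put $a=ee'$. Make dyadic partitions $m\asymp M$ and $n\asymp M'$. By \eqref{eq:V} we may assume that $1/2\leq M,M'\leq PY^2$. By theorem \ref{thm:kuz} it remains to estimate
\begin{equation}\label{eq:kl1}
\sum_{m,n}\frac{\tau(m)\tau(n)}{\sqrt{mn}}\psi\left(\frac mM\right)\psi\left(\frac n{M'}\right)\sum_c\frac{S(lm,-n;c)}{c}F^-\left(\frac{4\pi\sqrt{lmn}}{c}\right),
\end{equation}
where $F(t)=F_0(t)V(am,t)V(n,t)$.

\begin{lem}\label{lem:Fminus}
For $m,n\geq1/2$ one has
\begin{equation*}
F^-(x)=YF_1(m,n,x)+O\left(Y^{-A}\min(1,x^{2/3})\right),
\end{equation*}
where $F_1$ is smooth, vanishes unless $Y/2\leq x\leq8Y$, and satisfies $m^in^{i'}x^j\partial_m^i\partial_n^{i'}\partial_x^jF_1\lle P^{2j}$.
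\end{lem}
\begin{proof}
By formula 10.32.7 of \cite{HMF}
\begin{gather*}
F^-(x)=\frac{4}{\pi^2}\int_{\R}\cos(x\sinh v)e^{2iYv}\phi(v)dv,\\
\phi(v)=\int_{\R}t\tanh(\pi t)V(am,t)V(n,t)e^{-P^2(t-Y)^2/Y^2+2i(t-Y)v}dt.
\end{gather*}
From \eqref{eq:V} with $\sigma=\eta$ we get $\phi^{(j)}(v)\lle Y^2(Y/P)^j(1+Y|v|/P)^{-A}$. This bound is preserved by $m\partial_m$ and $n\partial_n$. So we may truncate smoothly at $|v|\leq P^2/Y$. For $x\leq Y$ and for $x\geq4Y$ the truncated integral is negligible, by lemma \ref{lem:osc} with $D=Y+x$ and $Z=Y/P$. For $x\asymp Y$ we differentiate under the integral sign.

Finally, $F^-(x)\ll Y^{O(1)}x^{3/4}$ for $x\leq1$. This follows by expressing $K_{2it}$ through $I_{\pm2it}$ and moving the contours to $\Im t=\mp3/8$.
\end{proof}

By Weil's bound the error term contributes negligibly to \eqref{eq:kl1}. In the main term make a dyadic partition in $c$ and separate the variables by Mellin inversion. We are left with the sums
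\begin{equation}\label{eq:Sigma}
\Sigma=\frac{Y}{C\sqrt{MM'}}\sum_{c,m,n}\tau(m)\tau(n)S(lm,-n;c)w_1\left(\frac mM\right)w_2\left(\frac n{M'}\right)w_3\left(\frac cC\right),
\end{equation}
where the $w_i$ are supported in $[1,2]$, $w_i^{(j)}\ll P^{3j}$ and
\begin{equation}\label{eq:C}
\frac12\leq C\asymp\frac{\sqrt{lMM'}}{Y}.
\end{equation}

\subsection{Proof of theorem \ref{thm:level1}}

Write $g=(l,c)$, $l=gl_1$ and $c=gc_1$, so that $(l_1,c_1)=1$. Open the Kloosterman sum in \eqref{eq:Sigma}. Apply lemma \ref{lem:voronoi} to the sum over $m$ with modulus $c_1$, and to the sum over $n$ with modulus $c$. We index the dual terms by $m,n\in\Z$. The sign selects $\mathcal{J}^{\pm}$, the index $0$ stands for the main term, and $\tau(0)$ means $1$. Then
\begin{equation}\label{eq:dual}
\Sigma=\frac{Y\sqrt{MM'}}{C^3}\sum_{g|l}g\sum_{(c_1,l_1)=1}\sum_{m,n\in\Z}\tau(|m|)\tau(|n|)\,\mathcal{C}(m,n;c)\,\Omega_g(m,n,c_1),
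\end{equation}
where
\begin{equation*}
\mathcal{C}(m,n;c)=\sum_{\substack{x\bmod c\\(x,c)=1}}e\left(-\frac{\overline{xl_1}\,m}{c_1}+\frac{xn}{c}\right).
\end{equation*}
The weight $\Omega_g$ is supported in $C\leq gc_1\leq2C$, and $\Omega_g\lle1$. For $mn\neq0$ it is the product of $(C/c)^2w_3(c/C)$ and the integrals
\begin{equation*}
\int_1^2w_1(y)\mathcal{J}^{\pm}\left(\frac{4\pi\sqrt{|m|My}}{c_1}\right)dy,\qquad
\int_1^2w_2(y)\mathcal{J}^{\pm}\left(\frac{4\pi\sqrt{|n|M'y}}{c}\right)dy.
\end{equation*}
Each application of $m\partial_m$, $n\partial_n$ or $c_1\partial_{c_1}$ can be transferred to the $w_i$ and costs $O(P^3)$. By \eqref{eq:Y0}, \eqref{eq:K0} and integration by parts, we may restrict to $|m|\leq P^7M^*$ and $|n|\leq P^7N^*$, where
\begin{equation}\label{eq:duallength}
M^*=\frac{C^2}{g^2M}\lle\frac{l}{g^2},\qquad N^*=\frac{C^2}{M'}\lle l.
\end{equation}

\begin{lem}
The terms with $mn=0$ contribute $\lle Y^2$ to \eqref{eq:dual}.
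\end{lem}
\begin{proof}
We have
\begin{equation*}
|\mathcal{C}(0,0;c)|\leq c,\qquad|\mathcal{C}(0,n;c)|\leq(n,c),\qquad|\mathcal{C}(m,0;c)|\leq g\cdot(m,c_1).
\end{equation*}
By \eqref{eq:gcd} and \eqref{eq:C} these terms contribute
\begin{equation*}
\lle\frac{Y\sqrt{MM'}}{C^3}\sum_{c\leq2C}(l,c)\left(C+\frac{C^2}{M'}+\frac{C^2}{M}\right)\lle\frac{Y^2}{\sqrt l}+Y\sqrt{\frac{M}{M'}}+Y\sqrt{\frac{M'}{M}}.
\end{equation*}
This is $\lle Y^2$, since $1/2\leq M,M'\leq PY^2$.
\end{proof}

\begin{lem}
The terms with $mn\neq0$ contribute $\lle l^{1/2}Y^{1+2\theta}$ to \eqref{eq:dual}.
\end{lem}
\begin{proof}
Fix $g$ and write $g=g_0g_1$, where $g_0|l_1^{\infty}$ and $(g_1,l_1)=1$. Then $l_1g_0$ is coprime to $g_1c_1$, and the Chinese remainder theorem gives
\begin{equation*}
\mathcal{C}(m,n;c)=S(0,n;g_0)\,S\bigl(-g_1m\,\overline{l_1g_0},\,n;\,g_1c_1\bigr).
\end{equation*}
Fix the signs of $m$ and $n$, and make dyadic partitions $|m|\asymp m_0$, $|n|\asymp n_0$. We apply theorem \ref{thm:DI} in the variables $g_1|m|$, $|n|$ and $c_1$, with
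\begin{equation*}
r=l_1g_0,\quad s=g_1,\quad M_1=g_1m_0,\quad M_2=n_0,\quad C_1=C/g.
\end{equation*}
Here $rs=l$ and $C_0=C\sqrt{l_1/g_0}$. The condition $(c_1,r)=1$ is the same as $(c_1,l_1)=1$, and $M_1,M_2\lle rs$ by \eqref{eq:duallength}. The two sequences satisfy $\|a\|_2^2\lle m_0$ and, by \eqref{eq:gcd}, $\|b\|_2^2\lle g_0n_0$. So the sum over $c_1$, $m$ and $n$ is
\begin{equation}\label{eq:afterDI}
\lle\left(1+\frac{C_0}{\sqrt{g_1m_0n_0}}\right)^{2\theta}\left(C_0+\sqrt{g_1m_0n_0}\right)\sqrt{g_0m_0n_0}.
\end{equation}
This increases with $m_0n_0$, and $m_0n_0\lle M^*N^*$. By \eqref{eq:C}
\begin{equation*}
\sqrt{M^*N^*}=\frac{C^2}{g\sqrt{MM'}},\qquad\sqrt{g_1M^*N^*}\asymp\frac{C_0}{Y}.
\end{equation*}
Hence \eqref{eq:afterDI} is
\begin{equation*}
\lle Y^{2\theta}C_0\sqrt{g_0M^*N^*}=\frac{Y^{2\theta}C^3\sqrt{l_1}}{g\sqrt{MM'}}.
\end{equation*}
Substituting this in \eqref{eq:dual} we obtain $Y^{1+2\theta}\sqrt{l_1}$ for each $g|l$.
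\end{proof}

The last two lemmas complete the proof of theorem \ref{thm:level1}.

\section{The fourth moment: level $N$}\label{section7}

We return to $Q=NK$ and to the assumptions \eqref{eq:range}. Let $X$ and $w$ be as in lemma \ref{lem:hankel}, and put
\begin{equation}\label{eq:E}
E=\sum_{m,n}\tau(m)\tau(n)w\left(\frac mX\right)\overline{w}\left(\frac nX\right)\sum_{N|c}\frac{S(m,n;c)}{c}B\left(\frac{4\pi\sqrt{mn}}{c}\right).
\end{equation}

\begin{thm}\label{thm:off}
With $\Lambda$ defined by \eqref{eq:Lambda},
\begin{equation*}
E\lle\Delta X\left(1+\frac{K^{1/2}\Lambda}{N^{1/2}\Delta^{3/2}}\right).
\end{equation*}
\end{thm}

Make a dyadic partition $x\asymp R$ of the argument of $B$. Since $c\geq N$, we have $R\ll PK^2$. The part with $R<K/2$ is negligible by lemma \ref{lem:B} and Weil's bound. For the other $R$ we use lemma \ref{lem:BR}, and we denote by $E_R$ the sum \eqref{eq:E} with $B_R$ in place of $B$. In $E_R$ the modulus runs over
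\begin{equation}\label{eq:crange}
N|c,\qquad2\pi C\leq c\leq8\pi C,\qquad\text{where}\quad C=\frac XR=\frac{XT}{K^2}.
\end{equation}

\begin{lem}\label{lem:ER}
There are an admissible function $G$, numbers $\beta_c\ll1$ supported on \eqref{eq:crange}, and a function $w_0$ supported in $[1,2]$ with $w_0^{(j)}\ll P^{2j}$, such that
\begin{equation}\label{eq:ER}
E_R\lle1+\frac{X}{C^2}\Biggl|\sum_c\beta_c\sum_{m,n}\tau(m)\tau(n)S(0,m-n;c)w_0\left(\frac nX\right)G\left(\sqrt{\frac mn}\right)\Biggr|.
\end{equation}
\end{lem}
\begin{proof}
Open the Kloosterman sum and apply lemma \ref{lem:voronoi} in $m$. By lemma \ref{lem:hankel} only the terms with $Y_0$ are not negligible, and their character sum is $S(0,m-n;c)$. Insert the formula of lemma \ref{lem:hankel} and choose the worst $t$ and the worst sign. This gives \eqref{eq:ER} with $\beta_c=(C/c)^2c^{2it}$ and $w_0(y)=\overline w(y)y^{-it}$.
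\end{proof}

\begin{lem}\label{lem:smallT}
If $T\leq P^{10}$, then $E_R\lle\Delta X$.
\end{lem}
\begin{proof}
Here $1/R\lle K^{-2}\lle1/R$. By \eqref{eq:G} and lemma \ref{lem:BR} we have $G\lle\Delta/K^2$, and $G$ is supported in $|z-1|\lle1/R$. Thus $|m-n|\lle C$ in \eqref{eq:ER}. For fixed $n$ and $c$, the sum of $|S(0,m-n;c)|$ over these $m$ is $\lle C$ by \eqref{eq:gcd}, the term $m=n$ included. There are $O(C/N)$ moduli. Hence
\begin{equation*}
E_R\lle1+\frac{X}{C^2}\cdot\frac CN\cdot XC\cdot\frac{\Delta}{K^2}\lle\Delta X.\qedhere
\end{equation*}
\end{proof}

\begin{lem}\label{lem:largeT}
If $P^{10}<T\leq8PK/\Delta$, then
\begin{equation*}
E_R\lle1+\Delta X\,\frac{T^{1/2}}{N^{1/2}K}\left(T+\mathcal{M}^{1/2}\right),\qquad\mathcal{M}=\max_{d|N}\mathcal{M}(100T,d).
\end{equation*}
\end{lem}
\begin{proof}
By section \ref{section5}, in \eqref{eq:ER} the difference $m-n$ has a fixed sign, and $h=|m-n|$ satisfies
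\begin{equation}\label{eq:H}
h\asymp H:=XU=\frac{XT^2}{K^2}\leq PNT^2.
\end{equation}
For $z=\sqrt{m/n}$ the variable $u$ of \eqref{eq:coord} equals $\min(m,n)/h$, and $n=h/|1-z^2|$. We keep the restriction \eqref{eq:H} and write $w_0(n/X)$, by Mellin inversion, as an integral of $(n/X)^{is}$. The range $|s|>P^3$ is negligible. So for some $W$ of the form \eqref{eq:W}
\begin{equation}\label{eq:ERD}
E_R\lle1+\frac{X}{C^2}\Bigl|\sum_{h\asymp H}b(h)D(h;W)\Bigr|,\qquad b(h)=h^{is}\sum_c\beta_cS(0,h;c).
\end{equation}
Since $(Nc',h)\leq(N,h)(c',h)$, it follows from \eqref{eq:gcd} that
\begin{equation}\label{eq:bh}
b(h)\lle(N,h)\,C/N.
\end{equation}
Apply theorem \ref{thm:moto} and corollary \ref{cor:theta}. With $b_1(h)=b(h)\sqrt{h/H}$ we obtain
\begin{equation}\label{eq:spec}
\sum_{h\asymp H}b(h)D(h;W)\lle\frac{\Delta X^{1/2}}{K^2T^{1/2}}\left(S_1+S_2\right)+Q^{-A},
\end{equation}
where
\begin{gather*}
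S_1=\sum_{t_j\leq100T}\omega_jL(1/2,u_j)^2\Bigl|\sum_{h\asymp H}b_1(h)\lambda_j(h)\Bigr|,\\
S_2=\sum_{h\asymp H}|b_1(h)|\int_0^{100T}|\zeta(1/2+it)|^4dt.
\end{gather*}
By \eqref{eq:gcd}, \eqref{eq:H} and \eqref{eq:bh}
\begin{equation}\label{eq:S2}
S_2\lle CT\,\frac HN\lle CT^2\sqrt{H/N}.
\end{equation}

In $S_1$ we sort $h$ according to $d=(N,h)$ and use
\begin{equation*}
\lambda_j(dh_1)=\sum_{e|(d,h_1)}\mu(e)\lambda_j(d/e)\lambda_j(h_1/e).
\end{equation*}
By \eqref{eq:bh} the sum over $h$ becomes
\begin{equation*}
\frac CN\sum_{e|d|N}d\,\mu(e)\lambda_j(d/e)\sum_{h_2\ll H/d}b_{d,e}(h_2)\lambda_j(h_2),
\end{equation*}
with coefficients $b_{d,e}(h_2)\lle1$ that do not depend on $j$. Apply Cauchy's inequality, keeping $\lambda_j(d/e)$ together with $L(1/2,u_j)^2$, and then theorem \ref{thm:sieve} at level one. Since $T^2+H/d\lle NT^2/d$, we find that
\begin{equation}\label{eq:S1}
S_1\lle\frac CN\,\mathcal{M}^{1/2}\max_{d|N}\,d\left(T^2+\frac Hd\right)^{1/2}\left(\frac Hd\right)^{1/2}\lle CT\mathcal{M}^{1/2}\sqrt{H/N}.
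\end{equation}
Now $\sqrt{H/N}=TX^{1/2}N^{-1/2}K^{-1}$ and $X/C=K^2/T$. Combining \eqref{eq:ERD}, \eqref{eq:spec}, \eqref{eq:S2} and \eqref{eq:S1} we get
\begin{equation*}
E_R\lle1+\frac{K^2}{T}\cdot\frac{\Delta X^{1/2}}{K^2T^{1/2}}\cdot\frac{T^2X^{1/2}}{N^{1/2}K}\left(T+\mathcal{M}^{1/2}\right),
\end{equation*}
as required.
\end{proof}

\begin{proof}[Proof of theorem \ref{thm:off}]
There are $O(\log Q)$ values of $R$. By lemma \ref{lem:BR}, every non-zero $E_R$ is covered by lemma \ref{lem:smallT} or lemma \ref{lem:largeT}. In the latter $T\lle Y:=K/\Delta$. The estimate \eqref{eq:pointwise} and theorem \ref{thm:twisted} give
\begin{equation*}
\mathcal{M}\lle\min\left(N^{2\theta}Y^2,\ Y^2+NY^{1+2\theta}\right)\leq Y^2\Lambda^2.
\end{equation*}
Since $\Lambda\geq1$, lemma \ref{lem:largeT} yields $E_R\lle1+\Delta XY^{3/2}\Lambda N^{-1/2}K^{-1}$.
\end{proof}

\section{Proofs of the main theorems}\label{section8}

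\subsection{Proof of theorem \ref{thm:main}}

Since $\eta$ is arbitrary, it is enough to prove \eqref{eq:main} with $\lle$ in place of $\ll_{\epsilon}(NK)^{\epsilon}$.

Suppose first that \eqref{eq:range} holds. Apply lemma \ref{lem:afe}, and then lemma \ref{lem:trace} with $a_n=\tau(n)w_t(n/X)$, for which $\|a\|_2^2\lle X$. The set $\mathcal{H}$ has $\lle NK\Delta$ elements; this follows from lemmas \ref{lem:trace} and \ref{lem:B} with $a_n$ supported at $n=1$. By theorem \ref{thm:off}
\begin{equation*}
\sum_{f\in\mathcal{H}}|L(1/2,f)|^4\lle NK\Delta\left(1+\frac{K^{1/2}\Lambda}{N^{1/2}\Delta^{3/2}}\right).
\end{equation*}
Adding the holomorphic and the Maass cases we obtain \eqref{eq:main}.

It remains to remove \eqref{eq:range}. If $K<P^{100}$, then lemma \ref{lem:afe}, the bound \eqref{eq:omega} and theorem \ref{thm:sieve} show that the left side of \eqref{eq:main} is $\lle N$. Now let $K\geq P^{100}$. If $\Delta<P^{10}$, we enlarge $\Delta$ to $P^{10}$, which changes the right side by a factor $\lle1$. If $\Delta>K^{1/2}$, we cover $[K,K+\Delta]$ by $O(\Delta K^{-1/2})$ intervals of length $K^{1/2}$. By the cases already proved, each of them contributes
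\begin{equation*}
\lle NK^{3/2}+N^{1/2+\theta}K^{5/4}\ll NK^{3/2},
\end{equation*}
so the total is $\lle NK\Delta$.\qed

\subsection{Proof of theorem \ref{thm:weyl}}

Take $K=k$ in theorem \ref{thm:main} and keep only the term $f$.

If $N\leq k^{(1-2\theta)/(1+\theta)}$, choose $\Delta=(k/N)^{1/3}$. The assumption on $N$ is equivalent to $N\leq(k/\Delta)^{1-2\theta}$, and so $\Lambda\leq2$. Both terms in \eqref{eq:main} are then $O(N^{2/3}k^{4/3})$, which proves \eqref{eq:weyl}. For $\theta=7/64$ we have $(1-2\theta)/(1+\theta)=50/71$.

In general we use $\Lambda\leq N^{\theta}$ and choose $\Delta=\max\left(1,(k/N^{1-2\theta})^{1/3}\right)$. Then the second term in \eqref{eq:main} does not exceed the first, and
\begin{equation*}
|L(1/2,f)|^4\ll_{\epsilon}(Nk)^{\epsilon}\left(N^{2(1+\theta)/3}k^{4/3}+Nk\right).
\end{equation*}
This is \eqref{eq:allN}.\qed

\end{document}
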